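# Closed Instantons in Compact $G_2$-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact $G_2$-manifold with vanishing first Betti number contains infinitely many closed immersed associative submanifolds, and that these can be chosen to equidistribute.

First we build closed approximate solutions out of small simplices. Their singularities are pushed onto knots and removed by means of the complex structure which the cross product induces along a knot. Second we make the error smaller than any power of the volume, by inserting small rigid associatives with three planar ends. Third we choose a set of Lawlor necks which makes the linearized equation invertible, and we solve the equation exactly.

**Contents.** 1. Introduction. 2. Instantons and Knots. 3. Approximate Instantons. 4. Junctions. 5. Reducing the Defect. 6. Exact Instantons. 7. Concluding Remarks.

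## 1. Introduction

A $G_2$-manifold is a Riemannian seven-manifold $M$ with a parallel two-fold vector cross product. We write $\varphi$ for the corresponding three-form and $\psi=*\varphi$. The three-dimensional submanifolds preserved by the product are the associative submanifolds of Harvey and Lawson [HL]. Lee and Leung [LL] call them *instantons* and relate them to holomorphic curves: the product with the unit tangent of a knot is a complex structure on its normal bundle, and holomorphic motions of the knot sweep out instantons.

There are several proposals for counting closed instantons ([DS], [J2]). However, it has not been known whether a given compact $G_2$-manifold contains any. The known examples with full holonomy are fixed sets of symmetries [J1], or are found in metrics close to a degenerate limit ([CHNP], [B1], [DPW]). Even for one manifold with full holonomy, the existence of infinitely many is, as far as we know, only a prediction from physics [BDH]. We prove the following.

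**Theorem 1.** *Suppose $M$ is a closed connected $G_2$-manifold with $b_1(M)=0$, for example one with holonomy $G_2$. Then there are smooth closed immersed associative submanifolds $X_k$, not necessarily connected, whose tangent planes become uniformly distributed in the bundle of associative planes of $M$.*

Each $X_k$ has measure zero, so we obtain:

**Corollary 2.** *Such an $M$ contains infinitely many distinct closed connected immersed associative submanifolds, and their union is dense. For every three-form $\alpha$,*
$$\frac1{\mathrm{Vol}(X_k)}\int_{X_k}\alpha\longrightarrow\frac1{7\,\mathrm{Vol}(M)}\int_M\alpha\wedge\psi .$$

This may be compared with Donaldson's theorem on symplectic submanifolds [D]. The difficulty here is that the equation has index zero [Mc], so there are no continuous parameters with which to cancel obstructions. We use discrete choices instead. Three local models appear.

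| Piece | Local model | Purpose |
|---|---|---|
| Branch knot | line $\times$ holomorphic parabola | closes up the sheets |
| Junction | three planes joined by two necks | exerts a force which can be switched on |
| Contact | two planes joined by one neck | removes small eigenvalues |

Several ingredients come from earlier work. The first model is the construction of [LL], applied near a single knot. Matching pieces through an invariant measure follows Kahn and Markovic [KM], and chains with prescribed tangent planes were studied in [BI] and [DLY]. The extension of branched covers over a ball is classical [BE]. Lawlor necks [La] were glued into associatives by Nordström and Bera ([N], [B2]), and Pacini [P] built special Lagrangians with several planar ends. The linear algebra in section 6 is due to Mehrmann and Poloni [MP].

**Conventions.** Everything depends on a small number $\varepsilon$. A quantity is *polynomial* if it lies between $\varepsilon^{C}$ and $\varepsilon^{-C}$, where $C$ depends only on $M$. The letter $P$ denotes a large polynomial quantity, and $c$ a positive absolute exponent. Both may change from line to line. An estimate $O(\cdot)$ *at scale* $w$ includes all derivatives, each costing a factor $w^{-1}$. The sign $\lesssim$ also allows powers of $\log(1/\varepsilon)$. Implied constants never depend on $\varepsilon$.

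## 2. Instantons and Knots

In this section we set up the equation and prove two lemmas which are used later.

### 2.1 The Defect

Let $\mathbb G$ be the space of associative planes in $\mathbb R^7$, with its $G_2$-invariant probability measure. The stabilizer of $\Pi\in\mathbb G$ is transitive on the unit sphere of $\Pi^\perp$.

The *defect* of an oriented immersed three-manifold $X$ is the normal field $E$ with $\langle E,v\rangle=\psi(v,e_1,e_2,e_3)$, where $e_i$ is an oriented orthonormal frame. We have $\varphi(e_1,e_2,e_3)^2+|E|^2=1$ ([HL], compare [LL]). So $E=0$ characterizes instantons up to orientation.

For a small normal field $u$, define $E(u)$ by pulling back $\iota_{v}\psi$ from the graph of $u$, where $v$ is transported by the differential of the exponential map. Since $d\psi=0$, the map $E(\cdot)$ is locally a gradient. Its linearization $D$ is therefore symmetric. If $X$ has bounded geometry at scale $w$, then
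$$E(u)=E+Du+O\big((|\nabla u|+|u|/w)^2\big).\tag{1}$$
On a flat associative plane, $D$ is the Dirac operator [Mc]. Its fundamental solution is $\Gamma(x)F=\pm\, x\times F/4\pi|x|^3$.

### 2.2 Branching along a Knot

**Lemma 3.** *Let $f:L\to M$ be an immersion away from a link, with positive $f^*\varphi$ and $|E|=O(\varepsilon)$ there. Suppose that near each component of the link, $f$ is the double cover $(t,\zeta)\mapsto(t,\zeta^2)$ followed by an immersion of a solid torus. Suppose these data have bounded geometry at a polynomial scale. Then a perturbation near the link, of any prescribed small polynomial size, makes $f$ an immersion with $|E|=O(\varepsilon)$ and bounded geometry at a polynomial scale.*

**Proof.** Use Fermi coordinates $(t,z)$ on the solid torus. Along its core, $J=\partial_t\times{}$ is a complex structure on $\partial_t^\perp$. Up to $O(\varepsilon)$, the $z$-plane is a complex line. Choose a unit field $\nu(t)$ normal to the torus, and displace $f$ by
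$$\eta\,\chi(\zeta)\,(\operatorname{Re}\zeta\;\nu+\operatorname{Im}\zeta\;J\nu).$$
Here $\chi$ is a cutoff at a polynomial radius, so small that all frames vary by $O(\varepsilon)$ across its support.

Where $\chi=1$, the tangent planes are within $O(\varepsilon)$ of those of $\mathbb R\times\{(\zeta^2,\eta\zeta)\}$, uniformly for small $\eta$. This model is a line times a $J$-holomorphic curve, so it is associative. Elsewhere $f$ is already an immersion, and a sufficiently small polynomial $\eta$ changes its tangent planes by less than $\varepsilon$. $\blacksquare$

### 2.3 Force and Stress

Suppose the metric has been enlarged by a polynomial factor, and $X$ has volume about $m$ per unit volume of $M$. The *total force* of a normal field $f$ is the functional $\Phi_f(Y)=m^{-1}\int_X\langle f,Y\rangle$ on vector fields of $M$. The *stress* of a functional $\Phi$ is the least $\sigma$ such that
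$$|\Phi(Y)|\le\sigma\int_M\sup_{B(x,1)}\big(|\nabla Y|+|\nabla^2Y|\big)\,dx .$$
We write $\mathrm{st}(f)$ for the stress of $\Phi_f$. Since $M$ has no parallel vector field, $\mathrm{st}(f)\le P\,m^{-1}\|f\|_{L^1}$.

For the defect, $\Phi_E(Y)=m^{-1}\int_X\iota_Y\psi$. If $X'-X=\partial W$, then Stokes' theorem gives
$$\Phi_{E'}(Y)-\Phi_E(Y)=m^{-1}\int_W(\nabla Y)\cdot\psi ,\tag{2}$$
where endomorphisms act on forms as derivations. So a displacement changes the stress by at most a constant times its local mean size.

For an endomorphism $S$ and $\Pi\in\mathbb G$, define $S_\Pi\in\Pi^\perp$ by $\langle S_\Pi,v\rangle=(S\cdot\psi)(v,e_1,e_2,e_3)$. Put $\langle S,T\rangle_*=\int_{\mathbb G}\langle S_\Pi,T_\Pi\rangle$. If the tangent planes of $X$ are uniformly distributed, then by (2) the displacement $S_{TX}$ adds $\int\langle S,\nabla Y\rangle_*$ to the total force, to first order.

**Lemma 4.** *(i) If $\Phi(Y)=\int\langle\Sigma,\nabla Y\rangle$ with $\Sigma=O(\sigma)$ at a polynomial scale, there is $S=O(\sigma\log\frac1\varepsilon)$ at that scale with $\Phi(Y)+\int\langle S,\nabla Y\rangle_*=0$.*

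*(ii) If $\Phi$ has mass $O(e)$ on unit balls and stress $O(\sigma)$, there is $S$ with $|S|=O(\sigma\log\frac1\varepsilon)$ and $\nabla S=O(e\log\frac1\varepsilon)$ at unit scale, such that $\Phi+\int\langle S,\nabla\,\cdot\,\rangle_*$ has stress $O(e)$.*

**Proof.** The kernel of $\langle\ ,\ \rangle_*$ is the Lie algebra of linear maps preserving $\mathbb G$, which is $\mathfrak g_2\oplus\mathbb R$. So $\int\langle\nabla V,\nabla V\rangle_*$ dominates the squared norm of the conformal Killing operator. On a closed Ricci-flat manifold, conformal Killing fields are parallel. The associated second order operator is therefore elliptic and invertible.

Take $S=\nabla V$, where $V$ is its Green operator applied to $-\Phi$. In case (ii), first mollify $\Phi$ at unit scale, which changes it by a functional of stress $O(e)$. The second derivatives of the Green kernel are $O(\mathrm{dist}^{-7})$. Integrating between two polynomial scales gives the logarithms. $\blacksquare$

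## 3. Approximate Instantons

In this section we construct the manifold on which the rest of the proof takes place.

**Proposition 5.** *After enlarging the metric by a polynomial factor, there is a closed immersed $X_0$ of polynomial volume with the following properties.*

*(a) $E=O(\varepsilon)$ at unit scale, and $\mathrm{st}(E)=O(\varepsilon)$.*

*(b) In normal coordinates on any ball of radius $1/\varepsilon$, $X_0$ consists of discs within $O(\varepsilon^{10})$ of affine planes. Their density is $m(1+O(\varepsilon))$ on each ball of radius $\varepsilon^2$.*

*(c) Apart from exceptional discs, which make up a fraction $O(\varepsilon)$ of each of these small balls, the discs can be sampled as follows. There is a random direction $\omega$, within $O(\varepsilon)$ of a plane $\Pi(\omega)$ which is uniformly distributed in $\mathbb G$. To each affine plane of direction $\omega$ is attached a disc within $\varepsilon^9$ of it, chosen uniformly from at least $1/\varepsilon$ candidates. If the position of the affine plane is uniform, then the disc is uniform up to a factor $1+O(\varepsilon)$.*

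### 3.1 Positive Cycles

Let $s$ be a high power of $\varepsilon$. In this subsection we measure lengths in units of $s$. Let $\mathcal F$ be the $G_2$-frame bundle, with a fixed metric on the fibres. Let $E_1,E_2,E_3$ be the horizontal fields of a standard associative triple. For $x\in\mathbb R^3$, let $g\cdot x$ be the time-one flow of $\sum x_iE_i$ from $g$. These flows preserve volume. On bounded sets, $\mathcal F$ is within $O(s^2)$ of $\mathbb R^7\times G_2$, where they commute.

A tuple of points of $\mathcal F$ is *near* if it is within $O(\varepsilon)$ of some $(g\cdot x_0,\dots,g\cdot x_k)$ with bounded $x_i$. It is *fat* if in addition the $x_i$ span a $k$-simplex with volume bounded below. A fat 3-simplex is *positive* if the $x_i$ are positively oriented. The constants in these definitions will be enlarged finitely many times.

Let $V$ be a maximal $\varepsilon$-separated subset of $\mathcal F$. Take a smooth partition of unity $\lambda_v$, $v\in V$, with $\lambda_v$ supported in $B(v,4\varepsilon)$ and bounded below on $B(v,3\varepsilon)$. We use alternating chains and three chain maps:

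- $\mathrm{Rd}(g_0,\dots,g_k)=\sum\lambda_{v_0}(g_0)\cdots\lambda_{v_k}(g_k)[v_0,\dots,v_k]$;
- $\mathrm{Str}$ sends a near tuple to the current parametrized by its weighted centres of mass;
- $\mathrm{Wh}$ sends a current to a chain on $V$ by evaluating it on the Whitney forms of the $\lambda_v$.

On near tuples there is a homotopy $H$ with $\partial H+H\partial=\mathrm{Rd}-\mathrm{Wh}\,\mathrm{Str}$. It is defined inductively, by coning $(\mathrm{Rd}-\mathrm{Wh}\,\mathrm{Str}-H\partial)\sigma$ from the average of the rounded vertices of $\sigma$. Its values are chains of near simplices. Its norm and Lipschitz constant are at most $\varepsilon^{-C}$. Throughout this subsection $C$ is independent of $s$.

Triangulate $\mathbb R^3$ periodically, with the usual six simplices in each unit cube. Let $\mathcal A$ be the integral over $g\in\mathcal F$ of the six positive tuples $(g\cdot x_0,\dots,g\cdot x_3)$ of one cube.

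**Lemma 6.** *There is a polynomial $Q$ and an integral cycle on $V$, consisting of positive fat simplices with positive coefficients, whose coefficients differ from those of $Q\,\mathrm{Rd}\mathcal A$ by at most $Qs^2\varepsilon^{-C}$.*

**Proof.** *Step 1: a real cycle.* The smooth current $T_0=E_1\wedge E_2\wedge E_3$ has boundary $O(s^2)$. Its average under $G_2$ is a multiple of $\psi\wedge\mathrm{vol}_{\rm fibre}$. This is closed, because the curvature form wedged with $\psi$ vanishes. Averaging the homotopies along shortest paths in $G_2$ now shows that $\partial T_0$ bounds a current of density $O(s^2)$. So there is a cycle $T_1=T_0+O(s^2)$. Put
$$Z=\mathrm{Rd}\mathcal A-H\partial\mathcal A-\mathrm{Wh}(\mathrm{Str}\mathcal A-T_1).$$
Then $\partial Z=0$. After the substitutions $g\mapsto g\cdot e_i$, the faces in $\partial\mathcal A$ cancel in pairs up to displacements $O(s^2)$. In the same way $\mathrm{Str}\mathcal A$ agrees with $T_0$ up to $O(s^2)$ on $C^1$ test forms. Hence $Z-\mathrm{Rd}\mathcal A$ has coefficients at most $s^2\varepsilon^{-C}$.

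*Step 2: integrality.* Subdivide and round fixed integral cycles spanning $H_3(\mathcal F;\mathbb R)$, to get near cycles $\gamma_i$ of polynomial size. By coning as above, each near cycle is homologous through near simplices to its image under $\mathrm{Wh}\,\mathrm{Str}$. So $Z=\sum c_i\gamma_i+\partial Y$ with $Y$ near. Multiply by a large polynomial $Q$, and round the $c_i$ and the coefficients of $Y$. This gives an integral cycle $A+B$, where $A$ is the integer part of $Q\,\mathrm{Rd}\mathcal A$ and $|B|\le Qs^2\varepsilon^{-C}$.

*Step 3: fatness.* Fix generic points $z_0,\dots,z_3\in\mathbb R^3$ spanning a very large, nearly regular simplex. Let $v^{(k)}\in V$ be a point nearest to $v\cdot z_k$. Order $V$. For a $k$-simplex $\sigma$ with least vertex $v$, define
$$\Theta\sigma=v^{(k)}*\Theta\partial\sigma,\qquad H'\sigma=v^{(k)}*(\sigma-H'\partial\sigma),$$
starting from $\Theta v=v^{(0)}$ and $H'v=v^{(0)}*v$. Then $\Theta$ is a chain map and $\partial H'+H'\partial=1-\Theta$.

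Each simplex of $\Theta B$ has one vertex shifted by each $z_k$, so it is fat. Since $\partial B=-\partial A$ consists of lattice triangles, the simplices of $H'\partial B$ have finitely many shapes up to $O(\varepsilon)$. These are nondegenerate for generic $z_k$. So $A+\Theta B+H'\partial B$ is a cycle of fat simplices, and the correction to $A$ still obeys the required bound.

*Step 4: positivity.* Suppose a positive simplex $\sigma$ has a negative coefficient. Place its model in $\mathbb R^3$ well inside a large simplex $\Delta$ which is a union of lattice simplices.

Lift the vertices of $\sigma$ to height zero and those of $\Delta$ to generic positive heights. The lower convex hull gives a triangulation of $\Delta$ containing $\sigma$. Subdivide its faces on $\partial\Delta$ according to the lattice, and take joins. By compactness, the result can be chosen uniformly fat.

The difference between this triangulation and the lattice triangulation, rounded to $V$, is a cycle containing $\sigma$. Its only negative terms are lattice simplices, and each of these has coefficient at least $Q\varepsilon^{C}$ in $A$. Adding such cycles removes all negative coefficients, provided $s$ is a high enough power of $\varepsilon$. $\blacksquare$

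### 3.2 From Cycles to Immersions

We now realize this cycle in $M$. To a vertex we assign the exponential image of its associative plane. Inductively, to each edge, triangle and tetrahedron we assign a parametrized simplex, together with a three-dimensional sheet containing it which agrees near its faces with the sheets already chosen. All these are $O(\varepsilon)$ graphs over the flat model, so we can patch them with cutoffs. By fatness, the cutoffs can be taken independent of $\varepsilon$.

Take as many copies of each tetrahedron as its coefficient, and glue cancelling faces in pairs. Two glued tetrahedra are both positive, so they lie on opposite sides of their common face in one sheet. The resulting space is immersed away from its 1-skeleton. Near an edge or vertex it is a branched cover of a sheet, of polynomial degree.

Replace the branching along each edge by parallel arcs, labelled by transpositions with the same product. On a small sphere about a vertex, we then see a word in transpositions with product 1. We reduce this word by Hurwitz moves and by cancelling equal neighbours, as follows.

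Fix a letter $i$, and move the leftmost transposition containing $i$ to the right. When it meets another one containing $i$, either they cancel, or one move leaves only the second of the two containing $i$. A single such transposition cannot remain, since the product is 1. So $i$ disappears, and we go on to the next letter.

This takes polynomially many moves. Performing them on concentric spheres extends the cover over the ball, simply branched along disjoint arcs which have bounded geometry at a polynomial scale. Lemma 3 now gives a closed immersed manifold $L$ with $|E|=O(\varepsilon)$.

We return to the original metric and normalize the mass of $L$. It has two further properties.

(i) Its tangent planes are uniformly distributed up to $O(\varepsilon)$, when tested at scales above $s/\varepsilon$. The same holds after weighting by a function $\chi$ which is a fixed bump in the middle of each tetrahedron coming from $A$.

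(ii) As a current, $L=\mathrm{const}\cdot\psi+\partial W_1+W_2$. On balls of radius $s$, the mean densities of $W_1$ and $W_2$ are $O(\varepsilon s)$ and $O(s^2\varepsilon^{-C})$.

For (ii), join each straight simplex of $\mathcal A$ to its rounded realizations by geodesics of length $O(\varepsilon s)$. The side terms of these prisms cancel as in Step 1, and $T_0$ projects to a multiple of $\psi$. Changing the branching does not change the current, and the perturbation in Lemma 3 is negligible.

### 3.3 Balanced Families

**Proof of Proposition 5.** Fix vector fields $V_i$ spanning $TM$. Let $L_t$ be the image of $L$ under the time-one flow of $\sum t_iV_i$. Average over $t$ with a smooth even density supported at scale $b=s^{2/3}$. The position of each point of $L_t$ is a submersive function of $t$, so averaged quantities are smooth on $M$ at scale $b$.

The average of $\psi$ is $\psi+O(b^2)$, and $\psi\wedge\iota_Y\psi=0$. By (ii) and the invertibility of $\nabla^*\nabla$, the averaged total force is $\int\langle\Sigma,\nabla Y\rangle$ with $\Sigma=O(\varepsilon s)$ at scale $b$.

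Take $S$ from Lemma 4(i), and displace each $L_t$ by $\chi S_{TL_t}$ divided by the mean value of $\chi$. The slope of this displacement is $\lesssim\varepsilon$. By (2) and (i), the new $\Sigma$ is smaller by a factor $\lesssim\varepsilon$. A bounded number of repetitions makes $\Sigma$ smaller than any prescribed power of $\varepsilon$, without affecting the polynomial scale of the geometry.

At each point, the averaged distribution of tangent planes can be coupled to the uniform one with displacement $O(\varepsilon^c)$. We rename $\varepsilon^c$ as $\varepsilon$. Next choose a polynomial unit of length, so small that the sheets are flat and the averaged distribution is translation invariant, to a high power of $\varepsilon$, on balls of radius $1/\varepsilon$. Make $\Sigma$ small in this unit. Finally let $X_0$ be the union of the $L_t$ over a fine polynomial grid, with integer multiplicities approximating the density.

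This gives (a) and (b). For (c), divide the directions and positions of affine planes into cells of size $\varepsilon^{12}$, using smooth partitions of unity. Declare exceptional the direction cells of mass below $\varepsilon^{200}$. In each remaining direction cell the discs are evenly spread over the position cells, and we attach to an affine plane a random disc from its cell. $\blacksquare$

## 4. Junctions

From now on we use the metric of Proposition 5. In this section we construct small instantons which transmit forces between the sheets of $X_0$, and we choose the places where they may be inserted.

### 4.1 Lawlor Necks

Consider an associative in $\mathbb R^7$ with planar ends, and let $w=1+|x|$. We write $\|\cdot\|_\beta$ for the weighted Hölder norm of fields of size $w^{-\beta}$. It is of class $C^{1,1/2}$ for displacements and $C^{0,1/2}$ for defects.

The flat Dirac operator has no homogeneous solutions of degree strictly between $-2$ and $0$. By [LM], for $0<\beta<2$ the operator $D$ is Fredholm from weight $\beta$ to weight $\beta+1$, with kernel independent of $\beta$. By symmetry the cokernel equals the kernel.

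Two associative planes $\Pi_1,\Pi_2$ with zero intersection span a hyperplane $n^\perp$. They are special Lagrangian there for the complex structure $n\times{}$. In complex dimension three, every such pair is asymptotic to a Lawlor neck $N\cong S^2\times\mathbb R$, determined up to scale [La]. Its ends are graphs of $\pm q\,\Gamma n+O(w^{-3})$ with $q\ne0$.

We choose the sign of $n=n(\Pi_1,\Pi_2)$ so that the coefficient on $\Pi_1$ is $q>0$, and call $q$ the *charge*. Let $\xi$ be $n$ times a function which equals 1 far out on the first end and 0 on the second. Then $\zeta=D\xi$ has compact support.

**Lemma 7.** *The decaying kernel of $D$ on $N$ is spanned by the variation $Z$ of the charge. A bounded solution with limits $v_1,v_2$ satisfies $\langle v_1-v_2,n\rangle=0$. The map $(u,h)\mapsto Du+h\zeta$ is onto.*

**Proof.** The normal bundle is $\mathbb R\oplus T^*N$, and up to signs $D(f,\alpha)=(d^*\alpha,\,df+*d\alpha)$ [G]. For a decaying solution, $f$ is harmonic and hence zero. So $\alpha$ is the differential of a harmonic function of sublinear growth. Such a function is bounded and is determined by its two limits. This proves the first claim. The others follow by pairing with $Z$ in Green's formula. $\blacksquare$

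### 4.2 Rigid Junctions

**Definition.** A *junction* is a complete immersed associative in $\mathbb R^7$ with three ends, which are graphs of $\Gamma F_i+O(w^{-3})$ over affine planes $\Pi_i+o_i$. The vectors $F_i\in\Pi_i^\perp$ are its *forces*. It is *rigid* if $D$ has no decaying kernel.

The closed form $\iota_Y\psi$, for constant $Y$, vanishes on the junction and on the planes. Stokes' theorem then gives $\sum F_i=0$. On a rigid junction $D$ is invertible, so the junction deforms smoothly with its three affine planes. Scaling by $r$ multiplies the forces by $r^3$.

**Proposition 8.** *Let $\theta>0$. For almost every $(\Pi_1,\Pi_2,\Pi_3)$ there is a rigid junction with these directions whose forces are within $\theta$ of $(n,-n,0)$, where $n=n(\Pi_1,\Pi_2)$.*

**Proof.** Generically the vectors $n_i=n(\Pi_1,\Pi_i)$, $i=2,3$, are independent. Choose a unit $x\in\Pi_1$ with $\mu=\langle\Gamma(x)n_2,n_3\rangle\neq0$.

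For $d$ large, put a neck $N_2$ joining $\Pi_1$ to $\Pi_2$ at the origin, and a neck $N_3$ joining $\Pi_1$ to $\Pi_3$ at the point $d\cdot x$. Let their charges $(q_2,q_3)$ range over a small square about $(1,\theta/2)$. Add their tails on $\Pi_1$, cutting each off in the core of the other neck. Let $w$ be one plus the distance to the nearer core. The defect is $O(d^{-2})$ in weight 2.

Allow the end $\Pi_i$ to move by $h_in_i$. The linearized operator in $(u,h_2,h_3)$, with $u$ of weight 1, has index two. Impose on each core one linear condition which excludes $Z$. The operator is then uniformly invertible.

Indeed, otherwise rescale a sequence of approximate solutions at points where the weighted supremum is nearly attained. A limit on a neck vanishes, together with its $h_i$, by Lemma 7. A limit on a plane is $O(w^{-1})$, so it has removable singularities and also vanishes.

Contraction now gives junctions depending smoothly on $q$, with $(u,h)=O(d^{-2})$. As $d\to\infty$, the total displacement of $N_i$, multiplied by $d^2$, converges to a bounded solution. Lemma 7 gives
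$$d^2(h_2,h_3)\to\mu\,(q_3,q_2)$$
uniformly. So the image of $q\mapsto h$ has interior, and by Sard's theorem its differential is invertible at some $q$. The two $q$-derivatives span the kernel of the linearized operator. At this $q$ no nonzero combination of them has $h=0$, so the junction is rigid. $\blacksquare$

Fix a small absolute $\theta$, to be determined in Lemma 10. Finitely many compact families of rigid junctions cover all triples outside a set of measure $\theta$. Select one measurably, put $F_i=o_i=0$ on the remaining triples, and rotate by a uniform element of $G_2$. Translate so that $o_1=0$.

This gives a *random junction* with independent uniform directions. Given any one $\Pi_i$, the mean of $F_i$ is zero by symmetry. The mean deviation of the forces from $(n,-n,0)$ is at most $C\theta$.

**Lemma 9.** *Let $(\Pi_i,v_i)$, $i=1,2$, be independent copies of a uniform plane with an integrable normal vector, and let $n=n(\Pi_1,\Pi_2)$. Put $Y=\frac74\mathbb E\,v_1$. Then*
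$$\mathbb E|v_1-Y^\perp|\le C\,\mathbb E|\langle v_1-v_2,n\rangle| .$$

**Proof.** Put $\mathcal Kv=4\,\mathbb E(\langle v_2,n\rangle n\mid\Pi_1)$. Since $n$ is uniform in the unit sphere of $\Pi_1^\perp$, the right side controls $\|v-\mathcal Kv\|_{L^1}$. The operator $\mathcal K$ factors through an equivariant operator on $\mathbb G$ with bounded kernel, so it is compact. It remains to find its fixed vectors.

If $v=\mathcal Kv$, then $v$ is a continuous function of the plane and $\mathbb E\langle v_1-v_2,n\rangle^2=0$. So $\langle v(\Pi),n\rangle$ is independent of $\Pi\subset n^\perp$. This function of $n$ is linear on each $\Pi^\perp$. Any two vectors lie in some $\Pi^\perp$, so it is linear on $\mathbb R^7$. Thus $v=Y^\perp$. $\blacksquare$

### 4.3 Random Sites

A *site of size* $r<1$ is chosen as follows.

1. Choose a uniformly random ball of radius $1/\varepsilon$, a point $y_1$ of $X_0$ in it, and two independent directions $\omega_2,\omega_3$ as in Proposition 5(c).
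2. Take a random junction with the corresponding three associative planes. If $y_1$ is on an exceptional disc, use any associative plane within $O(\varepsilon)$ of that disc.
3. For $i=2,3$, take the random disc attached to the plane of direction $\omega_i$ through $y_1+ro_i$. Let $y_i$ be its point nearest to $y_1+ro_i$.

The $y_i$ are the *marked points*, and $y_1+ro_i$ are their *planned positions*. For a normal field $v$, put $g(v)=\sum\langle F_i,v(y_i)\rangle$. We normalize the law $\mathbb E$ of the site to have total mass $\mathrm{Vol}(X_0)$. Each $y_i$ then has bounded density.

A *contact* is defined in the same way, using two planes, zero offsets and forces $(n,-n)$. We omit a $G_2$-invariant set of pairs of measure $\theta$, so that the planes are uniformly transverse.

Let $a$ be a very small power of $1/\varepsilon$, and put $R=a^3$. Cover $X_0$ by intrinsic balls of radius $R$ with bounded overlap, called *patches*. Take a partition of unity $\chi_\alpha$ at this scale. For normal vectors $v_\alpha$ at their centres, extended by parallel transport, put
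$$v=\sum\chi_\alpha v_\alpha,\qquad\|v\|=R^3\sum|v_\alpha| .$$
We call a normal field $f$ *balanced at level* $e$ if $|f|=O(e\log\frac1\varepsilon)$ and
$$|\Phi_f(Y)|\lesssim e\int_M\sup_{B(x,1)}\big(|\nabla Y|+|\nabla^2Y|+\varepsilon^c|Y|\big).$$

**Lemma 10.** *There is an absolute $\gamma\in(0,\frac12)$ such that, for $f$ balanced at level $e$,*
$$\int\langle f,v\rangle-Ce\log\tfrac1\varepsilon\;\mathbb E\,g(v)_+\lesssim e\,a^{-\gamma}\|v\| .$$

**Proof.** Call a term negligible if it is $\lesssim a^{-\gamma}\|v\|$. We argue in one ball of radius $1/\varepsilon$ and then average over the balls. The argument has range $O(a)$, so the boundary layers are negligible.

The conditional means of the forces vanish, so $\mathbb E g_+=\frac12\mathbb E|g|$ up to a negligible term. Put $\Delta=\mathbb E|\langle v(y_1)-v(y_2),n\rangle|$.

As in Lemma 9, $v(y_1)$ equals $4\,\mathbb E(\langle v(y_2),n\rangle n\mid y_1)$ in $L^1$, up to $C\Delta$ and a negligible term. This expression depends only on the position $x$ and the direction $\omega$. Averaging it along the disc with a bump of radius $a$ costs only $(a/R)\|v\|$.

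Apply this averaged identity three times on the nonexceptional discs. The result is an average of translates of functions which have been convolved with bumps on three independent planes.

The sum map from these three planes to $\mathbb R^7$ has least singular value below $t\gg\varepsilon$ with probability $O(t^c)$, even given any one of the planes. This holds because its squared determinant is a nonzero polynomial. Outside this event, the triple convolution has a kernel whose gradient is $O(1/ta)$ in $L^1$. Take $t=a^{-1/4}$. Then mollifying in $x$ at scale $\sqrt a$ has a negligible effect.

So $v$ agrees with a function $v'(x,\omega)$ which is smooth at scale $\sqrt a$, up to $C\Delta$ and a negligible term. For $v'$ the offsets $ro_i$ are negligible, and we apply Lemma 9 at each $x$. We obtain a vector field $Y$, smooth at scale $\sqrt a$, with $m\int|Y|\le C\|v\|$ and
$$\|v-Y^\perp\|_{L^1}\le C\Delta+\text{negligible}.$$
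One more use of the first identity extends this to the exceptional discs. The constant $C$ here is independent of $\theta$.

Since $\sum F_i=0$, we may subtract $Y$ when evaluating $g$. Thus
$$\Delta\le\mathbb E|g|+C\theta\|v-Y^\perp\|_{L^1}+\text{negligible}.$$
For small $\theta$ the middle term is absorbed. Finally, write $\int\langle f,v\rangle=\int\langle f,v-Y^\perp\rangle+m\Phi_f(Y)$. The last term is $\lesssim ea^{-1/2}\|v\|$. $\blacksquare$

We now fix all the scales. Let $\rho=\varepsilon^K$. We take $K$ so large that $\rho^{-1/1000}$ exceeds the polynomial quantities in section 6. Their exponents depend only on Proposition 5.

For $0\le k\le k_1$, where $2^{k_1}>4K$, put
$$a_k=\varepsilon^{-\kappa100^k},\qquad R_k=a_k^3,\qquad\ell_k=a_k^{10}.$$
Here $\kappa>0$ is chosen after $K$. It is so small that every power of an $a_k$ which occurs below is absorbed by $\varepsilon^c$.

Put $e_j=\varepsilon a_0^{-\gamma j/2}$. The indices $j$ with $e_j\ge\rho^{15/4}$ are the *generations*, and their number is independent of $\varepsilon$. Generation $j$ has *epoch* $k$ if $\varepsilon^{2^{k+1}}<e_j\le\varepsilon^{2^k}$. Its sites have size $r_j$, where
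$$r_j^3=a_k^4\,e_j\log^2\tfrac1\varepsilon .$$
Contacts have epoch $k_1$.

**Proposition 11.** *We can choose sites for all generations, and contacts, with the following properties.*

*(a) Marked points of epochs $k\le k'$ are at least $a_k$ apart on $X_0$. Over every unit ball, the $\ell_k$-neighbourhood of the marked points of epochs above $k$ occupies a fraction at most $\ell_k^{-2}$ of $X_0$.*

*(b) If $f$ is balanced at level $e_j$, some subset of the sites of generation $j$ satisfies*
$$\Big|\int\chi_\alpha f-r_j^3\sum\chi_\alpha(y_i)F_i\Big|\lesssim e_j\,a_k^{-\gamma}R_k^3\quad\text{for every patch }\alpha .\tag{3}$$
*Each patch contains $O(a_k^5)$ marked points of this generation.*

*(c) The same holds for contacts at any level $e$, with real coefficients $\lesssim a_{k_1}^4e$ in place of a subset.*

**Proof.** For each generation, and for the contacts, take $a^{-4}\mathrm{Vol}(X_0)$ independent samples, where $a=a_k$. There are polynomially many patches and cells, so Chernoff's bound applies to all of them at once. It gives the counts in (a) and (b).

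We use symmetrization and the contraction principle [LT, Theorem 4.12]. The latter says that a 1-Lipschitz function vanishing at 0 can be removed from the terms of a Rademacher supremum at the cost of a factor 2. Applied to the positive part, these bound the expectation of
$$\sup_{\|v\|\le1}\Big|a^4\sum_{\rm sites}g(v)_+-\mathbb E g(v)_+\Big|$$
by $Ca^4R^{-3}$ times the expectation of $\max_\alpha|\sum\pm\chi_\alpha(y_i)F_i|$. That expectation is $\lesssim a^{5/2}$. So with probability close to 1 the supremum is at most $a^{-1}$.

List the samples in decreasing order of epoch. Discard one of epoch $k$ if it has a marked point within $a_k$ of an earlier marked point. By Chernoff's bound, these neighbourhoods fill a fraction $O(1/a_k)$ of each patch, and of each set of candidates in Proposition 5(c). The martingale form of the bound then shows that each patch loses $O(a^4)$ marked points. This changes the supremum by $O(a^{-1})$, and gives the separation in (a).

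Lemma 10 now yields, for every $v$,
$$\int\langle f,v\rangle-r_j^3\sum_{\rm sites}g(v)_+\lesssim e_ja^{-\gamma}\|v\| .$$
By separation of convex sets, (3) holds with weights in $[0,1]$ on the sites. The same argument proves (c). Rounding the weights independently to 0 or 1 adds an error $\lesssim r_j^3a^{5/2}$, which is within the bound in (3). $\blacksquare$

Finally we move all marked points to their planned positions, using bumps of unit radius. This changes $X_0$ by $O(\varepsilon^9)$.

## 5. Reducing the Defect

In this section we use the generations one after another. The sites of each epoch are much denser than those of later epochs. They can therefore remove the defect while the later sites are held in place.

A *network* is a closed immersed manifold obtained from $X_0$ by inserting junctions at some of the sites. Near a junction of size $r$, let $w$ be $r$ plus the distance to its centre, and let $w=1$ beyond unit distance. We require the network to be within $O(\varepsilon^cw)$, at scale $w$, of the scaled junction or of $X_0$ respectively.

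We regard a field on the sheets as a field on the network by cutting it off at $w\sim r$. If the field is of size $U$ at unit scale, then this cutoff and the replacement of $D$ by the flat operator cause an error $O(\varepsilon^cUw^{-2})$.

By rigidity, scaling and a Neumann series, we have the following fact.

**(L)** *Given $f$, there is $u$ supported within unit distance of the junctions such that $Du=f$ on $\{w\le\frac12\}$ and $\|u\|_\beta\le C\|f\|_{\beta+1}$. The same $u$ works for any fixed finite set of $\beta\in(0,2)$.*

**Proposition 12.** *Let $j$ be a generation of epoch $k$. Suppose $X$ is a network using only earlier generations, such that:*

- *$E=O(e_jw^{-2})$ at scale $w$, and $\mathrm{st}(E)=O(e_j\ell_k)$;*
- *the marked points of later epochs are at their planned positions;*
- *the unused marked points of epoch $k$ are within $O(\varepsilon^{2^k-1/10})$ of theirs.*

*Then there is a network satisfying the same conditions for $j+1$.*

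**Proof.** We drop the indices from $e,a,R,\ell,r$. Call the marked points of later epochs *pinned*.

*Step 1.* Use (L) to remove the defect near the junctions. All junctions have size at least $e^{1/3}$, so the quadratic term in (1) is $O(\varepsilon^cew^{-2})$. The same will hold in the steps below.

*Step 2.* Take $S$ from Lemma 4(ii). Displace by $S_{TX}$, cut off at scale $\ell$ so as to vanish at the pinned points. This displacement has size $\lesssim e\ell$ and slope $O(e\log\frac1\varepsilon)$. By (2), Proposition 5(b),(c) and Proposition 11(a), the new stress is $\lesssim e$.

The defect is now $f+O(\varepsilon^cew^{-2})$. Here $f$ is a field on the sheets, $f=O(e\log\frac1\varepsilon)$ at unit scale, and $f$ is balanced at level $e$.

*Step 3.* Choose sites as in (3), and put $\mu=f-r^3\sum F_i\delta_{y_i}$. Let $\Gamma_\ell$ be $\Gamma$ cut off at radius $\ell$. Then $D\Gamma_\ell=\delta-k_\ell$ with $k_\ell=O(\ell^{-3})$ at scale $\ell$. We displace the sheets by $u=-\Gamma_\ell*\mu$, computed in normal coordinates. Its singular parts are the tails $r^3\Gamma F_i$.

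At a chosen site the marked points have drifted by $O(\varepsilon^cr)$, since $r\geq\varepsilon^{2^{k+1}/3}$. Their tangent planes have turned by $O(\varepsilon^c)$. So the nearest affine associative planes carry a rigid junction whose forces are $r^3(F_i+O(\varepsilon^c))$. We insert it, using its actual tails and interpolating at $w\sim r$.

The curvature of the sheets causes an error $O(\varepsilon^cr^3w^{-2})$. The higher terms of the tails, cut off at unit distance, cause an error $O(r^4)$. Hence the new defect is $k_\ell*\mu+O(\varepsilon^cew^{-2})$. By (3),
$$|k_\ell*\mu|\lesssim e\,(a^{-\gamma}+R/\ell).$$

*Step 4.* Consider a point at least unit distance from the new junctions. Patches within $10R$ of it contribute $\lesssim a^5r^3+eR$ to $u$. A patch at distance $d>10R$ contributes $\lesssim eR^3(a^{-\gamma}d^{-2}+Rd^{-3})$. Summing, we get $|u|\lesssim e\ell a^{-\gamma}$.

Cancel $u$ at the pinned points with disjoint bumps of radius $\ell$. This adds a defect $\lesssim ea^{-\gamma}$. By (2), Steps 3 and 4 add a stress $\lesssim e\ell a^{-\gamma}$. These bounds are $O(e_{j+1})$ and $O(e_{j+1}\ell)$ respectively. The unused marked points have moved by $\lesssim e\ell$. $\blacksquare$

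**Remark.** The proof also applies to $E+f_0$, where $f_0$ is a fixed field supported away from the junctions, of size and stress $O(\rho^3)$. In the generations below level $\rho^3$, carrying $f_0$ along changes its total force by $O(P\rho^6)$, which is harmless.

## 6. Exact Instantons

A small defect is not enough, because $D$ may have arbitrarily small eigenvalues. In this section we remove them by gluing necks at some of the contacts. Put
$$\tau=\rho^{-7/4},\qquad\beta=1/100 .$$

### 6.1 Choice of Contacts

Apply Proposition 12 until $e_j\le\rho^3$, and call the resulting network $X'$. At each contact $p$, two sheets still pass through one point. Let $n_p$ be their common unit normal, and let $\delta_p$ be the functional $u\mapsto\langle u(y_1)-u(y_2),n_p\rangle$.

Solve $D\Gamma_p=\delta_p$ exactly on the two unit discs, and cut the solution off. Then $\Gamma_p=\pm\Gamma n_p+O(\mathrm{dist}^{-1})$ and
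$$D\Gamma_p=\delta_p+b_p,$$
where $b_p$ is smooth, bounded and supported at distance at least $\frac12$ from the marked points. Put $Bu=(\langle u,b_p\rangle)_p$ and $B^*q=\sum q_pb_p$. By symmetry,
$$\delta_p(u)=\langle Du,\Gamma_p\rangle-(Bu)_p .\tag{4}$$

**Lemma 13.** *For every $f$ on $X'$ there is a solution of $Du+B^*q=f$ with $\|u\|_1+|q|\le P\|f\|_2$.*

**Proof.** Use the norm $\|f\|_2+\mathrm{st}(f)/\ell_{k_1}$. Repeat Steps 1 to 3 of Proposition 12 for the linear equation, with no pinned points and with Proposition 11(c) in place of (b). Subtracting multiples of the $\Gamma_p$ replaces the point sources by the $b_p$.

The linearization of (2) controls the stress of $Du$, up to terms involving $E$ which are $O(P\rho^2)\|u\|_1$. The sources $\delta_p$ have zero total force, so the same identity controls the stress of $B^*q$.

The estimates in Steps 3 and 4 now leave a remainder whose norm is smaller by a factor $\lesssim a_{k_1}^{-\gamma}$. No derivatives are lost, and we sum the Neumann series. $\blacksquare$

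**Proposition 14.** *There is a set $I$ of contacts with the following property. Given $f$ supported in $\{w\ge\frac12\}$ and $h\in\mathbb R^I$, there are $u$ and $q\in\mathbb R^I$ with $Du+B^*q=f$, $(Bu)|_I=h$ and*
$$|q|+\tau^{-1}\|u\|_\beta\le P\big(\|f\|_2+\tau^{-1}|h|\big).$$

**Proof.** Suppose $Du+B^*q=0$. Pairing with the solutions in Lemma 13 bounds $u$ weakly by $P(|q|+|Bu|)$. Elliptic estimates, and the invertibility of $D$ on the junctions, then give
$$\|u\|_\beta\le P(|q|+|Bu|).\tag{5}$$

Let $N$ be the number of contacts. Since $D$ has index zero, Lemma 13 shows that these solutions form a space of dimension $N$. By (5) and the symmetry of $D$, the pairs $(q,\tau^{-1}Bu)$ form a Lagrangian subspace $\mathcal L\subset\mathbb R^{N}\times\mathbb R^N$.

For each $I$, project $\mathcal L$ onto the coordinates $\tau^{-1}(Bu)_p$ with $p\in I$ and $q_p$ with $p\notin I$. Because $\mathcal L$ is Lagrangian, one of these projections is invertible. Following [MP], choose $I$ to maximize the absolute value of the determinant.

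Then $\mathcal L$ is the graph of a matrix which is symmetric up to signs. Changing the membership of one or two indices in $I$ multiplies the determinant by the corresponding principal minor. So these minors have absolute value at most 1, and all entries are at most $\sqrt2$.

Now correct a solution from Lemma 13 by the appropriate element of $\mathcal L$, and use (5). Near a junction that solution satisfies $Du=0$, so it too is bounded in weight $\beta$. $\blacksquare$

### 6.2 Gluing

**Proof of Theorem 1.** Apply the remaining generations to $E+\rho^3\sum_{p\in I}b_p$. We obtain a network $X''$ with
$$E=-\rho^3\sum_{p\in I}b_p+O(\rho^{15/4}w^{-2}).$$
Its junctions have size at least $\rho^{5/4}$, and its contacts are still exact intersections.

*The necks.* At each $p\in I$, insert the Lawlor neck of charge $\rho^3$. Use $\rho^3\Gamma_p$ as the leading term of its tails, cut off the higher terms at unit distance, and interpolate at distance about $\rho$. Call the result $X$, and extend the definition of $w$ to these necks.

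The leading terms cancel $-\rho^3\sum b_p$. The higher terms are $O(\rho^4w^{-3})$, and the equation differs from the flat one by a relative error $O(w)$. So the defect of $X$ is $O(\rho^{15/4}w^{-2})$ near the junctions, and $O(\rho^{15/4}+\rho^4w^{-3})$ elsewhere.

Let $Z_p=O(w^{-2})$ be the variation of this construction with respect to the charge. Then $DZ_p=b_p+O(\rho w^{-3})$.

On $X$ we use the norms
$$|||f|||=\tau^{-1}\|f\|_{1+\beta}+\|f\|_{3-\beta},$$
$$|||u|||=\inf\Big\{\tau^{-1}\|u_0\|_\beta+|q|\ :\ u=u_0+\sum q_pZ_p\Big\}.$$
The estimates above give
$$|||E|||\le C\rho^{15/4}.\tag{6}$$

*A right inverse.* Let $|||f|||\le1$. Near each junction we solve $Du=f$ by (L). Near each neck we solve $Du+h_p\zeta_p=f$ exactly, by Lemma 7 and a Neumann series. Here $\zeta_p=O(\rho^{-1})$ is supported in $w\le C\rho$, and scaling gives $|h_p|\le C\tau\rho^{-\beta}$.

These local solutions are $O(\tau)$ in weight $\beta$ and $O(1)$ in weight $2-\beta$. Cutting them off therefore leaves $\sum h_p\zeta_p+f_1$, where $f_1=O(1)$ is supported in $w\geq\frac12$.

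Apply Proposition 14 on $X'$ to $f_1$ and $-h$. We get $(u,q)$ with
$$|q|+\tau^{-1}\|u\|_\beta\le P\rho^{-\beta}.$$
By (4), $\delta_p(u)=h_p+O(P\rho^{-\beta})$.

We transfer $u$ to $X$ as follows. At a neck there is a vector $Y$ with $u(y_2)=Y^\perp$ and $u(y_1)=Y^\perp+\delta_p(u)n_p$. Continue $u$ across the neck as $Y^\perp+\delta_p(u)\xi$, cutting off the difference in the core. At the junctions added after $X'$, simply cut $u$ off. Then add $\sum q_pZ_p$. There are four errors.

| Source | Pointwise size, up to $P\rho^{-\beta}$ | Norm, up to $P\rho^{-3\beta}$ |
|---|---|---|
| $DZ_p-b_p$ | $\rho w^{-3}$ | $\rho^{3/4}$ |
| $(\delta_p(u)-h_p)\zeta_p$ | $\rho^{-1}$ on the core | $\rho^{7/4}$ |
| continuation across a neck | $\tau\rho^3w^{-3}$ | $\rho$ |
| passage from $X'$ to $X''$ | $\tau w^{-1-\beta}\min(1,\rho^3w^{-3})$ | see below |

For the last row, we use that $X''$ differs from $X'$ by displacements of size at most $P\rho^3w^{-2}$, and by junctions of size at most $P\rho$. This error has norm at most $P\rho^{-\beta}$, but its weight $3-\beta$ part is at most $P\rho^{1/4-3\beta}$. We remove it near the junctions by one more application of (L). What remains has norm at most $P\rho^{1/4-3\beta}$.

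By the choice of $K$, the total remainder has norm below $\frac12$. So $D$ has a right inverse of norm at most $P\rho^{-\beta}$.

*The nonlinear term.* If $|||u|||\le1$, then $|\nabla u|+|u|/w\le C\tau w^{-1-\beta}$, with an additional $Cw^{-3}$ on the necks. We have $w\ge\rho^{5/4}$ everywhere and $w\ge\rho$ on the necks. Substituting in (1), the second derivative of $E(\cdot)$ has norm at most $C\tau^2=C\rho^{-7/2}$ on the ball $|||u|||\le\rho^{7/2}$. On this ball $|\nabla u|+|u|/w$ is small.

By (6) and the choice of $K$,
$$(P\rho^{-\beta})^2\,\rho^{-7/2}\,|||E|||\le P\rho^{1/4-2\beta}\longrightarrow0 .$$
So the contraction principle gives $u$ with $E(u)=0$. Its graph is a closed immersed associative of class $C^{1,1/2}$. It is minimal, and therefore smooth.

Outside a fraction $O(\varepsilon^c)$ of its volume, this associative is $O(\varepsilon^c)$-close to $X_0$ in $C^1$. By Proposition 5, its tangent planes become uniformly distributed as $\varepsilon\to0$. $\blacksquare$

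The formula in Corollary 2 follows because the mean of the associative three-vectors is dual to $\varphi/7$.

## 7. Concluding Remarks

Our instantons are immersed, and we have not proved that they can be chosen embedded. Their homology classes approach the ray dual to $[\psi]$, but we do not prescribe them. It would be interesting to know which classes near this ray contain an instanton, and how these solutions contribute to the counts proposed in [DS] and [J2].

The branes of a $G_2$-manifold, in the sense of [LL], are its coassociative submanifolds. Two of them generically meet along curves, so necks between them are not local, and our method does not apply to them.
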